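# Walsh's ergodic theorem for Hardy field and tempered sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove norm convergence of multiple ergodic averages for nilpotent groups of transformations along Hardy field functions of polynomial growth. No independence is assumed. The only hypothesis excludes a logarithmic obstruction, and it is necessary. We give a formula for the limit, which also covers tempered functions and mixtures with polynomials. In particular, for any number of commuting transformations and any non-integer $c>0$, the averages along $\lfloor n^c\rfloor$ have the same $L^2$ limit as the averages along $n$. This proves a conjecture of Frantzikinakis, and it gives the multidimensional Szemerédi theorem with dilations $\lfloor n^c\rfloor$.

## 1. Introduction

Walsh [Wa], extending Tao [Ta], proved that multiple ergodic averages with polynomial iterates converge in $L^2$ whenever the transformations generate a nilpotent group. At the end of [Ko], Koutsogiannis points out that no such theorem is known for Hardy field or tempered functions. He also asks what happens when these iterates are combined with polynomials.

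The basic test case is a conjecture of Frantzikinakis ([F1, Problem 5], [F4, Problem 29], [FK, Conjecture 1]). It states that for commuting $T_1,\dots,T_\ell$ and non-integer $c>0$,

$$\lim_{N\to\infty}\frac1N\sum_{n\le N}T_1^{\lfloor n^c\rfloor}f_1\cdots T_\ell^{\lfloor n^c\rfloor}f_\ell=\lim_{N\to\infty}\frac1N\sum_{n\le N}T_1^{n}f_1\cdots T_\ell^{n}f_\ell .\tag{1}$$

### 1.1. Previous results

- For powers of a single transformation, Host–Kra theory applies. Frantzikinakis [F1] proved (1) in that case. Bergelson, Moreira and Richter [BMR] and Tsinas [Ts] treated wide classes of Hardy families.
- For commuting transformations, Frantzikinakis [F2] treated Hardy functions of different growth, and Koutsogiannis [Ko] treated tempered functions of different growth. Donoso, Koutsogiannis, Kuca, Sun and Tsinas [DKKST] obtained seminorm estimates and joint ergodicity results for pairwise independent Hardy sequences.
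- For general commuting transformations, (1) was proved for $\ell=2$ and $1<c<23/22$ by Daskalakis [Da]. Frantzikinakis and Kuca [FK] proved it for $\ell=2$ and all $c$, as an identity of weak limits. They left open norm convergence and the case $\ell\ge3$.
- Walsh's theorem was recently extended to generalized (bracket) polynomials [GP]. This class does not contain sequences such as $\lfloor n^{3/2}\rfloor$.

### 1.2. New results

Throughout, $G$ is a nilpotent group of invertible measure-preserving transformations of a probability space $(X,\mu)$, viewed as a group of operators on functions. A *polynomial map* $g:\mathbb Z^m\to G$ has the form
$$g(k)=T_1^{p_1(k)}\cdots T_r^{p_r(k)},$$
with $T_i\in G$ and integer-valued polynomials $p_i$. A *polynomial product* is a map
$$\Pi:\mathbb Z^m\to L^2(\mu),\qquad \Pi(k)=g_1(k)f_1\cdots g_\ell(k)f_\ell ,$$
where the $g_j$ are polynomial maps and $f_j\in L^\infty(\mu)$.

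We write $\mathbb E$ for normalized averages, and $f\prec g$ when $f/g\to0$ at $+\infty$. Floors of vectors are taken coordinatewise. Limits of $L^2$-valued averages are norm limits.

A *Hardy field* is a field of germs of real functions at $+\infty$ that is closed under differentiation. A *weight* is a positive nonincreasing $C^1$ function $w$ on $[1,\infty)$ with $W(x):=\int_1^xw\to\infty$. We put
$$\mathbb E^w_{n\le N}u_n=\sum_{n\le N}w(n)u_n\Big/\sum_{n\le N}w(n).$$

**Theorem A (convergence).** *Let $a=(a_1,\dots,a_m)$ consist of functions of polynomial growth from a Hardy field. The following are equivalent.*

*(i) For every nilpotent $G$ and every polynomial product $\Pi$ on $\mathbb Z^{1+m}$, the averages $\mathbb E_{n\le N}\Pi(n,\lfloor a(n)\rfloor)$ converge.*

*(ii) For every real linear combination $f$ of the $a_i$ and every $p\in\mathbb R[x]$, either $f-p$ is bounded or $\log x\prec f-p$.*

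*If (ii) fails, the averages in (i) still converge with $\mathbb E^w$ in place of $\mathbb E$, for a weight $w$ depending only on $a$.*

Let $\mathcal T$ be the class of tempered functions used in [BH, Ko]. It consists of the smooth $g$ such that $xg^{(j+1)}(x)/g^{(j)}(x)$ has a finite limit for every $j\ge0$, the limit $\alpha$ for $j=0$ is positive, and $g^{(\lceil\alpha\rceil)}\to0$.

**Theorem B (limit formula).** *Suppose that $a=(a_1,\dots,a_m)$ satisfies one of the following.*

*(H) The $a_i$ lie in a Hardy field and have polynomial growth, and $\log x\prec f-p$ for every nontrivial linear combination $f$ of the $a_i$ and every $p\in\mathbb R[x]$.*

*(T) Every nontrivial linear combination of the $a_i$ lies in $\mathcal T$.*

*Then, for every polynomial product $\Pi$ on $\mathbb Z^{1+m}$,*
$$\lim_{N\to\infty}\mathbb E_{n\le N}\,\Pi(n,\lfloor a(n)\rfloor)=\lim_{N\to\infty}\mathbb E_{n,k_1,\dots,k_m\le N}\,\Pi(n,k).\tag{2}$$

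Hardy and tempered functions can also be mixed in (2); see §6. Take $\Pi(n,k)=\Pi_0(n)\prod_iT_i^{k_i}f_i$, with $\Pi_0$ a polynomial product. The limit is then
$$\Big(\lim_{N\to\infty}\mathbb E_{n\le N}\Pi_0(n)\Big)\prod_i\mathbb E(f_i\mid\mathcal I(T_i)),$$
where $\mathcal I(T_i)$ is the invariant $\sigma$-algebra. So in the mixed averages asked about in [Ko], the non-polynomial iterates decouple from the polynomial ones and contribute the expected factors.

**Corollary C.** *Let $c>0$ be a non-integer.*

1. *Identity (1) holds in $L^2$ for every $\ell$, whenever $T_1,\dots,T_\ell$ generate a nilpotent group.*
2. *For commuting transformations, (1) remains true when the left side is averaged over primes $n$.*
3. *If $E\subset\mathbb Z^d$ has positive upper Banach density and $S\subset\mathbb Z^d$ is finite, then $E$ contains a translate of $\lfloor n^c\rfloor S$ for infinitely many $n$, even for infinitely many primes $n$.*

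Write $[x]=\lfloor x+\frac12\rfloor$ for the nearest integer.

**Theorem D (recurrence).** *Let $a=(a_1,\dots,a_m)$ consist of functions of polynomial growth from a Hardy field. Suppose that $p(0)=0$ whenever $p\in\mathbb R[x]$ and $f-p\to0$ for some linear combination $f$ of the $a_i$. Let $g_1,\dots,g_\ell:\mathbb Z^m\to G$ be polynomial maps whose exponents vanish at $0$. If $\mu(A)>0$, then*
$$\lim_{N\to\infty}\mathbb E^w_{n\le N}\int 1_A\prod_{j=1}^\ell g_j([a(n)])1_A\,d\mu>0 .$$
*Here $w=1$ if condition (ii) of Theorem A holds, and otherwise $w$ is the weight constructed for that theorem.*

### 1.3. The general theorem

All these results follow from one statement. Let $b$ be a function that is $C^j$ near $+\infty$ for each $j$. Call it *regular of index $\alpha\ge0$* if
$$|b^{(j)}(x)|=x^{\alpha-j+o(1)}\qquad\text{for every }j\ge1 .$$
A *scale* is a finite list $b_1,\dots,b_d$ of regular functions such that $|b_i^{(j)}/b_{i'}^{(j)}|$ tends to $0$ or $\infty$ whenever $i\ne i'$ and $j\ge1$. This is automatic for functions of different indices.

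A weight $w$ is *adapted* to the scale if, for every $b_i$ of index $0$, the function $w/|b_i'|$ is eventually monotone and is $o(W)$. For $w=1$ this says that $x|b_i'(x)|\to\infty$.

**Main Theorem.** *Let $b_1,\dots,b_d$ be a scale with an adapted weight $w$, and let*
$$a(x)=P(x)+\sum_{i=1}^db_i(x)u_i+\varepsilon(x),\tag{3}$$
*where $P\in\mathbb R[x]^m$, $u_i\in\mathbb R^m$ and $\varepsilon(x)\to0$. Let $V$ be the span of the $u_i$. Call a coordinate $j$ rational if it vanishes on $V$ and $P_j-P_j(0)\in\mathbb Q[x]$. Assume that $P_j(\mathbb Z)\cap\mathbb Z=\emptyset$ for each rational $j$. Then*
$$\lim_{N\to\infty}\mathbb E^w_{n\le N}\,\Pi(\lfloor a(n)\rfloor)=\lim_{R\to\infty}\mathbb E_{(n,v)\in B_R}\,\Pi(\lfloor P(n)+v\rfloor)\tag{4}$$
*for every polynomial product $\Pi$ on $\mathbb Z^m$ and every Følner sequence $(B_R)$ in $\mathbb Z\times V$. In particular, both limits exist.*

The assumption on rational coordinates is a normalization. For such $j$, the sequence $P_j(n)$ takes finitely many values modulo $1$. Suppose that $\varepsilon_j$ is eventually nonnegative, or eventually negative. Adding to $a_j$ a small positive, respectively negative, constant then achieves the assumption and leaves $\lfloor a_j(n)\rfloor$ unchanged for large $n$.

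Formula (4) does not evaluate the contribution of the polynomial part. In particular, we do not extend to $\ell\ge3$ the results of [FK] on intersective polynomials, or their limit formula for polynomials such as $\sqrt2n^2+n$.

### 1.4. Method

We use no characteristic factors, inverse theorems or nilmanifolds. We define a hierarchy of functions on $\mathbb Z^{d_1}\times\mathbb R^{d_2}$ whose levels are closed under convex combinations and pointwise limits (§2). Because of this closure, the squared distance between a finite average and its limit lies one level down, where an inductive hypothesis controls it. This gives an equidistribution criterion for approximate orbits of a unipotent map (§3). Smoothed polynomial products belong to the hierarchy (§4), and the Taylor coefficients of a scale satisfy the criterion (§5).

Several ingredients are adapted from earlier work.

- The idea that pairing with a limit of averages lowers complexity is Walsh's [Wa]; see also [A2].
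- Section 4 is a form of PET induction [Be, Lb].
- Step 2 of §3 is a version of the Mautner phenomenon. Austin [A1] used time changes for a related purpose in continuous time.
- Taylor expansion on short intervals is used as in [F1, Ts].

## 2. Sets of finite order and their means

Let $Y=\mathbb Z^{d_1}\times\mathbb R^{d_2}$, with identity component $Y^\circ$. Fix an automorphism $\sigma=\sigma_1\times\sigma_2$ of $Y$, where $\sigma_1$ and $\sigma_2$ are unitriangular matrices, integer and real respectively. We abbreviate "bounded and uniformly continuous" to BUC.

A *mean* is a positive linear functional $\mathfrak m$ on the scalar BUC functions with $\mathfrak m(1)=1$. Every mean is a weak\* limit of finitely supported probability measures. Følner sets are taken to be compact, and an ultrafilter limit of Følner averages is a translation-invariant mean.

If $F$ is BUC with values in a Hilbert space, define $\mathfrak m(F)$ by $\langle\mathfrak m(F),\xi\rangle=\mathfrak m\langle F,\xi\rangle$. The *kernel* of $F$ is $K_F(y,y')=\langle F(y),F(y')\rangle$.

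A set $\mathcal S$ of scalar functions is *tame* if it is uniformly bounded and uniformly equicontinuous. Its *hull* $\operatorname{hull}\mathcal S$ is the pointwise closure of the set of finite sums
$$\sum_i\lambda_ic_i(\cdot+v_i),\qquad c_i\in\mathcal S,\quad v_i\in Y,\quad \sum_i|\lambda_i|\le1 .$$
The hull is tame, and it is compact for pointwise convergence.

A function $K$ on $Y\times Y$ *dominates* $c$ if $K(y,y')-c(y)\overline{c(y')}$ is a positive semidefinite kernel. Equivalently, $K=K_F$ and $c=\langle F,\xi\rangle$ for some Hilbert-valued $F$ and some $\|\xi\|\le1$. (Represent the difference as $K_{F_1}$ and take $F=c\oplus F_1$.) If $K$ is BUC, so is $F$.

For a set $\mathcal K$ of functions on $Y\times Y$ and $h,h'\in\mathbb Z$, define the set of *slices*
$$\mathcal K_{h,h'}=\{\,y\mapsto K(\sigma^hy+v,\sigma^{h'}y+v') : K\in\mathcal K,\ v,v'\in Y\,\}.$$

**Definition.** A bounded set of constants has *weak order* $\le0$ and *order* $\le0$. Now let $\mathcal S$ be tame, and let $\mathcal K$ be a tame set on $Y\times Y$ such that each member of $\mathcal S$ is dominated by a member of $\mathcal K$.

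- $\mathcal S$ has *weak order* $\le r+1$ if $\mathcal K$ can be chosen so that $\mathcal K_{0,0}$ has weak order $\le r$.
- $\mathcal S$ has *order* $\le r+1$ if $\mathcal K$ can be chosen so that every $\mathcal K_{h,h'}$ has order $\le r$, and $\mathcal K$ has finite weak order on $Y\times Y$.

The (weak) order of a function is that of its singleton. Weak order does not involve $\sigma$, and order $\le r$ implies weak order $\le r$.

**Lemma 2.1.** *Each of the properties "weak order $\le r$" and "order $\le r$" implies the same property for $r+1$. Each passes to subsets, scalar multiples, finite unions and hulls. Weak order $\le r$ is also preserved by composition with a continuous homomorphism $\pi:Y'\to Y$.*

*Proof.* We use induction on $r$, first for weak order and then for order. A constant $c$ is dominated by the constant $|c|^2$, which starts the induction for the first claim. Subsets and unions are clear. If $\mathcal K$ serves for $\mathcal S$, then $|\lambda|^2\mathcal K$ serves for $\lambda\mathcal S$, and $\mathcal K\circ(\pi\times\pi)$ serves for $\mathcal S\circ\pi$.

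If $K_i$ dominates $c_i$ and $\sum|\lambda_i|\le1$, then $\sum|\lambda_i|K_i$ dominates $\sum\lambda_ic_i$, by Cauchy–Schwarz. Domination is also preserved by simultaneous translation and by pointwise limits. Since $\operatorname{hull}\mathcal K$ is compact, each member of $\operatorname{hull}\mathcal S$ is dominated by a member of $\operatorname{hull}\mathcal K$. Finally, $(\operatorname{hull}\mathcal K)_{h,h'}\subset\operatorname{hull}(\mathcal K_{h,h'})$. ∎

**Lemma 2.2.** *All invariant means agree on a function $c$ of finite weak order.*

*Proof.* This is clear for constants. Let $c=\langle F,\xi\rangle$ have weak order $\le r+1$, with $K_F\in\mathcal K$ as in the definition. Let $\mathfrak m,\mathfrak m'$ be invariant means, and put $A=\mathfrak m(F)$ and $A'=\mathfrak m'(F)$. By invariance,
$$\langle F(y),A\rangle=\mathfrak m_v\,K_F(y,y+v).$$
As a function of $y$, this lies in $\operatorname{hull}\mathcal K_{0,0}$, so it has weak order $\le r$. By induction $\mathfrak m$ and $\mathfrak m'$ agree on it, that is, $\langle A,A\rangle=\langle A',A\rangle$. Symmetrically, $\langle A',A'\rangle=\langle A,A'\rangle$. Hence $A=A'$. ∎

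We denote the common value by $\mathsf M(c)$. The averages of $c$ over any Følner sequence converge to it.

Suppose that $K_F$ has finite weak order. Then $\langle\mathfrak m(F),\mathfrak m'(F)\rangle=\mathsf M(K_F)$ for all invariant means $\mathfrak m,\mathfrak m'$, because the iterated mean is invariant on $Y\times Y$. So $\mathfrak m(F)$ does not depend on $\mathfrak m$, and we call it $\mathsf M(F)$.

Say that a function is *derived from* $F$ if it is a scalar multiple of a pointwise norm limit of sums $\sum\lambda_iF(\cdot+v_i)$ with $\sum|\lambda_i|\le1$. Its kernel then lies in a multiple of $\operatorname{hull}\{K_F\}$.

**Lemma 2.3.** *Suppose that $K_F$ has finite weak order. Let $(B_R)$ be a Følner sequence in a closed subgroup $H\le Y$, and put $A_RF(y)=\mathbb E_{v\in B_R}F(y+v)$. Then the norm limit $F_H(y)=\lim_RA_RF(y)$ exists for every $y$. The function $F_H$ is $H$-invariant, and*
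$$\lim_{R\to\infty}\mathsf M\big(\|A_RF-F_H\|^2\big)=0,\qquad \mathsf M(F_H)=\mathsf M(F).$$

*Proof.* The group $H$ is again a product of copies of $\mathbb Z$ and $\mathbb R$. For fixed $y$, the function $(v,v')\mapsto K_F(y+v,y+v')$ has finite weak order on $H\times H$. So $\langle A_RF(y),A_{R'}F(y)\rangle$ converges as $R,R'\to\infty$, and $A_RF(y)$ is a Cauchy sequence. The limit is $H$-invariant by the Følner property. By Riemann sums, $A_RF$, $F_H$ and $A_RF-F_H$ are derived from $F$.

Put $\tilde F=F-F_H$, which is also derived from $F$. The function $(y,v,v')\mapsto K_{\tilde F}(y+v,y+v')$ has finite weak order on $Y\times H\times H$. Fix an invariant mean $\mathfrak m$ on $Y$ and a nonprincipal ultrafilter $\omega$. By Lemma 2.2, the two invariant means
$$\mathfrak m_y\lim_{R\to\omega}\mathbb E_{v,v'\in B_R}\qquad\text{and}\qquad\lim_{R\to\omega}\mathfrak m_y\,\mathbb E_{v,v'\in B_R}$$
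agree on this function. The first gives $0$. The second gives $\lim_\omega\mathsf M(\|A_RF-F_H\|^2)$. Since $\omega$ is arbitrary, the first formula follows. The second follows from it, because $\mathsf M(A_RF)=\mathsf M(F)$. ∎

Taking $H=Y$ shows that all Følner averages of $F$ converge in norm to $\mathsf M(F)$.

Call a Hilbert-valued function $F$ *$r$-good* if $K_F$ has finite weak order and every $\{K_F\}_{h,h'}$ has order $\le r$. Call it *good* if it is $r$-good for some $r$. By Lemma 2.1, a function derived from an $r$-good function is $r$-good. By definition, every function of order $\le r+1$ has the form $\langle F,\xi\rangle$ with $F$ being $r$-good.

## 3. An equidistribution criterion

We write $\nu(F)=\int F\,d\nu$. In this section, test functions are Hilbert-valued and limits are in norm.

**Theorem 3.1.** *Let $(\nu_N)$ be probability measures on $Y$ with the following properties.*

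*(E1) $\nu_N(F\circ\sigma-F)\to0$ for every BUC function $F$.*

*(E2) There are closed subgroups $(\sigma-1)Y^\circ=H_0\le H_1\le\dots\le H_p=Y$ such that $\nu_N(F(\cdot+u)-F)\to0$ whenever $u\in H_i$ and $F$ is BUC and $H_{i-1}$-invariant.*

*Then $\nu_N(F)\to\mathsf M(F)$ for every good $F$.*

*Proof.* Let $(S_r)$ be the statement that $\nu_N(c)\to\mathsf M(c)$ for every $c$ of order $\le r$. The statement $(S_0)$ is trivial. We assume $(S_r)$ and prove the theorem for $r$-good $F$. This implies $(S_{r+1})$ and closes the induction.

**Step 1.** *Let $F$ be $r$-good and let $H$ be a closed subgroup. If $\nu_N(F(\cdot+u)-F)\to0$ for all $u\in H$, then $\nu_N(F-F_H)\to0$.*

For fixed $R$, dominated convergence gives $\nu_N(F-A_RF)\to0$. The function $A_RF-F_H$ is $r$-good, so $\|A_RF-F_H\|^2$ has order $\le r$. By Jensen's inequality and $(S_r)$,
$$\limsup_N\|\nu_N(F-F_H)\|^2\le\lim_N\nu_N\big(\|A_RF-F_H\|^2\big)=\mathsf M\big(\|A_RF-F_H\|^2\big).$$
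Now let $R\to\infty$ and use Lemma 2.3.

**Step 2.** *Put $Z_j=(\sigma-1)^jY^\circ$. Let $j\ge1$, let $F$ be $r$-good and $Z_{j+1}$-invariant, and let $u\in Z_j$. Then $\Delta=F(\cdot+u)-F$ satisfies $\nu_N(\Delta)\to0$.*

Write $u=(\sigma-1)z$ with $z\in Y^\circ$. Since $(\sigma-1)u\in Z_{j+1}$, we have
$$\sigma^tz\equiv z+tu\pmod{Z_{j+1}}\qquad(t\in\mathbb Z).$$
Let $t=h-h'\ne0$. Translating $y$ by $\sigma^{-h'}z/t$ gives
$$\mathsf M_y\big\langle F(\sigma^hy),\Delta(\sigma^{h'}y)\big\rangle=\mathsf M_y\big\langle F(\sigma^hy+u+z/t),\Delta(\sigma^{h'}y+z/t)\big\rangle .$$
By uniform continuity, deleting the two terms $z/t$ changes the right side by $o(1)$ as $|t|\to\infty$, uniformly in $h,h'$. Therefore
$$\mathsf M\langle\Delta\circ\sigma^h,\Delta\circ\sigma^{h'}\rangle\to0\qquad\text{as }|h-h'|\to\infty .\tag{5}$$
The function $\Delta$ is $r$-good, so these inner products have order $\le r$. By (E1), Jensen's inequality and $(S_r)$, for every $R$,
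$$\limsup_N\|\nu_N(\Delta)\|^2\le\lim_N\nu_N\big(\|\mathbb E_{h\le R}\,\Delta\circ\sigma^h\|^2\big)=\mathbb E_{h,h'\le R}\,\mathsf M\langle\Delta\circ\sigma^h,\Delta\circ\sigma^{h'}\rangle .$$
By (5), the right side tends to $0$ as $R\to\infty$.

**Step 3.** Since $\sigma$ is unipotent, there is a finite chain
$$\{0\}\le\dots\le Z_2\le Z_1=H_0\le H_1\le\dots\le H_p=Y .$$
Suppose that $F$ is $r$-good and invariant under one group in this chain, and let $H$ be the next group. Either Step 2 or (E2) gives the hypothesis of Step 1. Hence $\nu_N(F-F_H)\to0$. The function $F_H$ is $r$-good and $H$-invariant, and it has the same mean as $F$. Moving up the chain, we replace $F$ by the constant $\mathsf M(F)$. ∎

## 4. Smoothed polynomial products are good

Let $\mathcal Q$ be the space of functions $q(n,v)=p(n)+\lambda(v)$ on $Y$, where $p$ is a real polynomial on $\mathbb Z^{d_1}$ and $\lambda$ is a linear form on $\mathbb R^{d_2}$. We call $\|\lambda\|$ the *slope* of $q$. For a polynomial product $\Pi$ on $\mathbb Z^m$ and $\phi\in C_c^\infty(\mathbb R^m)$, put
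$$\Pi_\phi(z)=\sum_{k\in\mathbb Z^m}\phi(z-k)\,\Pi(k)\qquad(z\in\mathbb R^m).$$

**Proposition 4.1.** *For every $q\in\mathcal Q^m$, the function $\Pi_\phi\circ q$ is good.*

We first set up the induction.

**Degrees on $Y$.** Since $\sigma$ is unitriangular, we can assign positive integer degrees to the coordinates of $Y$ so that $\sigma$ changes each coordinate by a combination of coordinates of lower degree. Let $\mathcal Q_e$ consist of the $q\in\mathcal Q$ of weighted degree $\le e$. Thus $\mathcal Q_0$ consists of the constants. On $Y\times Y$ we use the same degrees in both factors.

If $\gamma y=\sigma^hy+v$ and $\gamma'y=\sigma^{h'}y+v'$, then for $q\in\mathcal Q_e$ with $e\ge1$,
$$q\circ\gamma\in\mathcal Q_e,\qquad q\circ\gamma'-q\circ\gamma\in\mathcal Q_{e-1}.\tag{6}$$
The slopes of these functions are bounded in terms of $h,h'$ and the slope of $q$, independently of $v,v'$.

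**Degrees in $G$.** Only finitely many transformations occur in $\Pi$. We may therefore replace $G$ by a finitely generated free nilpotent group that acts through a quotient. Such a group embeds in the group of upper unitriangular integer matrices of some size $s$. Polynomial maps then have polynomial entries, since $T^p=\sum_{i<s}\binom pi(T-1)^i$.

Take infinitely many formal variables of each degree $0,1,2,\dots$. Those of degree $0$ are called *parameters*. Fix an integer $D\ge1$. For $e\ge0$, let $\mathfrak n_e$ be the set of strictly upper triangular $s\times s$ matrices of rational polynomials whose $(i,j)$ entry has weighted degree at most $D(j-i)-e$. A negative bound means that the entry is zero. Let $\mathcal P_e$ be the set of elements of $1+\mathfrak n_e$ that take values in $G$ at all integer points.

Each $\mathfrak n_e$ is an ideal of the nilpotent ring $\mathfrak n_0$. Hence $\mathcal P_0\supset\mathcal P_1\supset\dots\supset\mathcal P_{Ds}=\{1\}$ are normal subgroups of $\mathcal P_0$.

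Let $g=g(k,t)$, where $t$ denotes the parameters and $k_i$ has degree $e_i\ge1$. Choose new variables $k_i'$ of degree $e_i-1$, and put $g^*=g(k+k',t)$. If $g\in\mathcal P_e$, then $g^*-g\in\mathfrak n_{e+1}$, so
$$g^{-1}g^*\in\mathcal P_{e+1}.\tag{7}$$

**Basic sets.** Fix the following data:

- variables $k=(k_1,\dots,k_m)$ of degrees $e_i\ge1$, and finitely many parameters $t$;
- a finite nonempty set $\mathcal G\subset\mathcal P_0$ of maps in these variables;
- a constant $C$ and a bounded set $\Phi\subset C_c^\infty(\mathbb R^m)$, meaning that the supports lie in one compact set and each derivative is uniformly bounded.

The associated *basic set* consists of all functions
$$y\mapsto\sum_{k\in\mathbb Z^m}\phi(q(y)-k)\int\prod_{g\in\mathcal G}g(k,t)f_g\,d\mu ,\tag{8}$$
where $\phi\in\Phi$, $t$ is an integer vector, $\|f_g\|_\infty\le1$, and $q_i\in\mathcal Q_{e_i}$ has slope at most $C$.

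A basic set is tame. By invariance of $\mu$, it does not change when $\mathcal G$ is replaced by $g_0^{-1}\mathcal G$ with $g_0\in\mathcal G$. So we may assume $1\in\mathcal G$. A product in which a map occurs twice is brought to the form (8) using $gf\cdot gf'=g(ff')$.

**Lemma 4.2.** *Every basic set has finite order, with a bound independent of $C$ and $\Phi$.*

*Proof.* We run the argument twice. The first pass proves the assertion for weak order, on all groups $Y$. The second pass proves it for order. The extra requirement in the second pass is that the sets of kernels have finite weak order on $Y\times Y$, and this is supplied by the first pass.

*The case $\mathcal G=\{1\}$.* The functions (8) have the form $\Psi\circ q$. Here $\Psi$ ranges over a bounded subset of $C^\infty(\mathbb R^m/\mathbb Z^m)$, and $q\in\mathcal Q_e^m$ has bounded slopes. We treat all sets of this form by induction on $e$.

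For $e=0$ the functions are constant. In general, Fourier expansion and Cauchy–Schwarz show that $\Psi\circ q$ is dominated by $\Psi^\sharp(q(y)-q(y'))$, where
$$\Psi^\sharp(z)=\|\widehat\Psi\|_{\ell^1}\sum_{\xi\in\mathbb Z^m}|\widehat\Psi(\xi)|\,e^{2\pi i\xi\cdot z}.$$
The functions $\Psi^\sharp$ again form a bounded subset of $C^\infty$. So these kernels form a set of the same kind on $Y\times Y$. By (6), for fixed $h,h'$ their slices form a set of the same kind on $Y$, with $e-1$ in place of $e$. Thus the (weak) order is at most $e$.

*The general case.* Let $\tau_e(\mathcal G)$ be the number of nonidentity elements in the image of $\mathcal G\cap\mathcal P_e$ in $\mathcal P_e/\mathcal P_{e+1}$. We use induction on $(\tau_0,\dots,\tau_{Ds-1})$ in the lexicographic order. The zero vector is the case just treated.

Suppose that $1\in\mathcal G\neq\{1\}$. The function (8) equals $\langle F,\overline{f_1}\rangle$, where $f_1$ is the function attached to the identity map and
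$$F(y)=\sum_k\phi(q(y)-k)\prod_{g\ne1}g(k,t)f_g .$$
So (8) is dominated by $K_F$. Expanding the inner product shows that the kernels $K_F$ lie in a basic set on $Y\times Y$.

Fix $h,h'$, and let $\gamma,\gamma'$ be as in (6). Put $\tilde q=q\circ\gamma'-q\circ\gamma$ and $\psi(z,z')=\phi(z)\overline{\phi(z+z')}$. Writing the second summation variable as $k+k'$, we obtain
$$K_F(\gamma y,\gamma'y)=\sum_{k,k'}\psi\big(q(\gamma y)-k,\ \tilde q(y)-k'\big)\int\prod_{g\ne1}g(k,t)f_g\cdot g(k+k',t)\overline{f_g}\,d\mu .\tag{9}$$
The functions $\psi$ form a bounded subset of $C_c^\infty(\mathbb R^{2m})$. By (6) we have $\tilde q_i\in\mathcal Q_{e_i-1}$, and all slopes are bounded independently of $v,v'$.

If $e_i=1$, then $\tilde q_i$ is constant. In that case only boundedly many values of $k_i'$ contribute to (9), and they do not depend on $y$. We split the sum according to these values and treat $k_i'$ as a parameter in each piece. It follows that the slices lie in a scalar multiple of the hull of a basic set with maps
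$$\mathcal G'=g_0^{-1}\{g,g^*:g\in\mathcal G\setminus\{1\}\},$$
where $g_0$ is any element of $\mathcal G\setminus\{1\}$. Note that $1\in\mathcal G'$.

Let $e_*$ be the largest $e$ with $\tau_e(\mathcal G)>0$, and choose $g_0\in\mathcal G\cap(\mathcal P_{e_*}\setminus\mathcal P_{e_*+1})$. Each $g\ne1$ in $\mathcal G$ lies in $\mathcal P_e\setminus\mathcal P_{e+1}$ for some $e\le e_*$. By (7), $g^*$ has the same class as $g$ modulo $\mathcal P_{e+1}$.

If $e<e_*$, multiplication by $g_0^{-1}$ fixes this class. If $e=e_*$, it acts injectively on the classes and sends exactly one of them to the identity. Hence
$$\tau_e(\mathcal G')=\tau_e(\mathcal G)\quad(e<e_*),\qquad \tau_{e_*}(\mathcal G')=\tau_{e_*}(\mathcal G)-1 .$$
The set $\mathcal G'$ and the degrees of its variables do not depend on $h,h',C,\Phi$. By induction and Lemma 2.1, the slice sets have (weak) order at most some $r$ that is independent of $h,h',C,\Phi$. So the basic set has (weak) order at most $r+1$. ∎

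*Proof of Proposition 4.1.* We may assume $\|f_j\|_\infty\le1$. Give $k_i$ a degree $e_i\ge1$ with $q_i\in\mathcal Q_{e_i}$, and take $D$ so large that all the $g_j$ lie in $\mathcal P_0$. The kernel of $\Pi_\phi\circ q$ lies in a basic set on $Y\times Y$. By the computation (9), each set of its slices lies in a multiple of the hull of a basic set with maps $\{g_j,g_j^*:j\le\ell\}$. Apply Lemmas 4.2 and 2.1. ∎

## 5. Proof of the Main Theorem

### 5.1. An approximate unipotent orbit

Let $\alpha_i$ be the index of $b_i$. Choose $\beta\in(0,1)$ so that no nonzero number among the $\alpha_i$ and the $\alpha_i-\alpha_{i'}$ is an integer multiple of $\beta$. Write
$$\alpha_i=r_i\beta+\delta_i,\qquad r_i\in\mathbb Z_{\ge0},\quad0\le\delta_i<\beta .$$
Then $\delta_i=0$ only if $\alpha_i=0$, and $\delta_i=\delta_{i'}$ only if $\alpha_i=\alpha_{i'}$.

Let $Y$ have two integer coordinates $n,L$ and real coordinates $v_{i,j}$, for $1\le i\le d$ and $0\le j\le r_i$. Define
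$$\sigma(n,L,v)=(n+L,\,L,\,e^{\mathcal N}v),\qquad(\mathcal Nv)_{i,j}=\begin{cases}v_{i,j+1},&j<r_i,\\0,&j=r_i,\end{cases}$$
and
$$y(n,L)=\Big(n,\ L,\ \big(L^jb_i^{(j)}(n)\big)_{i,j}\Big).$$
For the finitely many $n$ at which this is undefined, choose the values arbitrarily.

Choose a random integer $J\in[1,N]$. Its probability is proportional to $J(w(J)-w(J+1))$ for $J<N$, and to $Nw(N)$ for $J=N$. Given $J$, choose integers $n\in[1,J]$ and $L\in[1,J^{1-\beta}]$ uniformly and independently. Let $\nu_N$ be the law of $y(n,L)$.

By telescoping, the law of $n$ is proportional to $w(n)$ on $[1,N]$. Also, $J\to\infty$ in probability as $N\to\infty$.

**Lemma 5.1.** *The measures $\nu_N$ satisfy (E1) and (E2).*

*Proof.* Except in the last case below, we prove the required limits conditionally on $J$, as $J\to\infty$. At a cost of $O(\eta)$, for arbitrary fixed $\eta>0$, we may then restrict to the range
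$$\eta J\le x\le2J,\qquad\eta J^{1-\beta}\le L\le J^{1-\beta},\tag{10}$$
where $x$ is the argument of the $b_i$. Uniformly in this range,
$$|L^jb_i^{(j)}(x)|=J^{\alpha_i-j\beta+o(1)}\qquad(j\ge1).$$

For $j=r_i+1$ this tends to $0$. Taylor's formula therefore gives $y(n+L,L)=\sigma y(n,L)+o(1)$. Since $L=o(J)$, property (E1) follows.

We turn to (E2). The operators $e^{\mathcal N}-1$ and $\mathcal N$ have the same image. Hence
$$H_0=\{v\in Y^\circ:v_{i,r_i}=0\text{ for all }i\},$$
and $Y/H_0$ has coordinates $n$, $L$ and $s_i=v_{i,r_i}$. Along our points,
$$s_i(x)=L^{r_i}b_i^{(r_i)}(x),\qquad|s_i'(x)|=J^{\delta_i-1+o(1)}\to0 .$$
Renumber the functions so that $s_{i'}'/s_i'\to0$ uniformly on (10) whenever $i'>i$. To do this, order them by decreasing $\delta_i$. When $\delta_i=\delta_{i'}$ we have $r_i=r_{i'}$, so the powers of $L$ cancel and the definition of a scale decides the order.

The functions of positive index come first; say they are $b_1,\dots,b_{d_0}$. For $i>d_0$ we have $s_i=b_i$, which does not depend on $L$. We form $H_1,H_2,\dots$ by adding to $H_0$ one coordinate axis at a time, in the order
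$$n,\quad s_1,\dots,s_{d_0},\quad L,\quad s_{d_0+1},\dots,s_d .$$
At each step, $F$ is a BUC function of the current coordinate and the later ones.

*The $n$-axis.* Replacing $n$ by $n+1$ changes each $s_i(n)$ by $o(1)$. So the average of $F(n+1,L,s(n))-F(n,L,s(n))$ telescopes, up to $o(1)$.

*The $L$-axis.* Here $F$ is evaluated at $(L,b_{d_0+1}(n),\dots,b_d(n))$. Given $J$ and $n$, the variable $L$ is uniform on a long interval, so the average again telescopes.

*The $s_i$-axis.* Convolution in the real variables approximates $F$ uniformly. We may therefore assume that $F$ has bounded derivatives of all orders in those variables. If $\mathbf e_i$ is the unit vector of the axis, then
$$F(\cdot+t\mathbf e_i)-F=\partial_i\int_0^tF(\cdot+\tau\mathbf e_i)\,d\tau .$$
So it suffices to prove $\nu_N(\partial_iF)\to0$ for every such $F$.

Fix $L$, and let $\Theta(x)$ be the value of $F$ at $L,s_i(x),\dots,s_d(x)$. By the chain rule and our numbering, at this point
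$$\partial_iF=\frac{\Theta'(x)}{s_i'(x)}+o(1).$$
Sums of $\partial_iF$ over $n$ may be replaced by integrals over $x$, because all the $s_{i'}'$ tend to $0$.

If $i\le d_0$, we obtain
$$\sum_{\eta J\le n\le J}\partial_iF=\int_{\eta J}^J\frac{\Theta'(x)}{s_i'(x)}\,dx+o(J).$$
The function $1/s_i'$ is monotone, since the derivatives of $b_i$ are eventually nonzero. Its size is $J^{1-\delta_i+o(1)}=o(J)$. As $\Theta$ is bounded, integration by parts shows that the integral is $o(J)$.

If $i>d_0$, nothing depends on $L$, and we use the unconditional law of $n$. Since $w$ is nonincreasing, for a fixed large $x_0$,
$$\sum_{n\le N}w(n)\,\partial_iF=\int_{x_0}^N\frac{w(x)}{b_i'(x)}\,\Theta'(x)\,dx+o(W(N)).$$
The function $w/b_i'$ is monotone and is $o(W)$. Integration by parts shows that the integral is $o(W(N))$. Since $\sum_{n\le N}w(n)\sim W(N)$, this proves (E2). ∎

### 5.2. Conclusion

Let $\phi\in C_c^\infty(\mathbb R^m)$. Define $F(n,v)=\Pi_\phi(P(n)+v)$ on $\mathbb Z\times V$, and let
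$$\pi:Y\to\mathbb Z\times V,\qquad\pi(n,L,v)=\Big(n,\sum_iv_{i,0}u_i\Big).$$
By Proposition 4.1, $F\circ\pi$ is good on $Y$, and $F$ is good on $\mathbb Z\times V$ with the identity automorphism. Since $\pi$ is a surjective homomorphism, it sends invariant means to invariant means. Thus $\mathsf M(F\circ\pi)=\mathsf M(F)$.

By uniform continuity, $F(\pi y(n,L))=\Pi_\phi(a(n))+o(1)$ as $n\to\infty$. Theorem 3.1 and Lemmas 5.1 and 2.3 now give
$$\lim_N\mathbb E^w_{n\le N}\,\Pi_\phi(a(n))=\mathsf M(F)=\lim_R\mathbb E_{(n,v)\in B_R}\,\Pi_\phi(P(n)+v).\tag{11}$$

It remains to remove the smoothing. Take $0\le\phi\le1$ supported in $(0,1)^m$ and equal to $1$ on $[\eta,1-\eta]^m$. Then
$$\Pi_\phi(z)=\phi(\{z\})\,\Pi(\lfloor z\rfloor),$$
where $\{z\}$ is the fractional part. On each side of (4), the smoothing error is at most $\sup\|\Pi\|$ times the corresponding average of $1-\phi(\{z\})$.

By (11) with $\Pi=1$, these two scalar averages have the same limit, and we may compute it using boxes in $\mathbb Z\times V$. If $j$ is not rational, then $P_j(n)+v_j$ is equidistributed modulo $1$. This is clear when $v_j$ is not identically zero on $V$, and it is Weyl's theorem otherwise. If $j$ is rational, then $P_j(n)$ stays a fixed distance away from $\mathbb Z$. So the common limit is at most $2m\eta$ for small $\eta$. Letting $\eta\to0$ proves (4). ∎

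## 6. Hardy field and tempered functions

We use standard facts about Hardy fields [Ro]. A Hardy field can be enlarged to contain the real constants, $\log x$ and all real powers of $x$. Its elements are eventually monotone, so all ratios have limits in $[-\infty,\infty]$. Finally, if $f,g$ are nonzero elements and neither has a finite nonzero limit, then
$$f\prec g\iff f'\prec g' .\tag{12}$$

We also use a simple observation. Suppose that in a finite-dimensional space of germs, the ratio of any two nonzero elements has a limit in $[-\infty,\infty]$. Then choosing one element of each growth rate gives a basis. Indeed, elements of distinct growth are linearly independent, and if $f/g\to\lambda\in\mathbb R$ then $f-\lambda g\prec g$.

**Lemma 6.1.** *Every tuple $a$ of functions of polynomial growth from a Hardy field has a decomposition (3) with an adapted weight and with all $\varepsilon_j$ in the enlarged field. Under condition (ii) of Theorem A, the weight $w=1$ is adapted.*

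*Proof.* Let all $a_j$ be $O(x^D)$, with $D$ a positive integer. The span of $1,x,\dots,x^D,a_1,\dots,a_m$ has a basis with distinct growth rates that contains these monomials. The other basis elements either tend to $0$ or are unbounded. Call the unbounded ones $b_1,\dots,b_d$. Expanding $a$ in this basis gives (3).

No $b_i$ has the growth rate of a monomial. Hence no derivative of $b_i$ vanishes identically or has a finite nonzero limit.

Let $\alpha_i=\lim\log|b_i|/\log x$. Apply (12) repeatedly to $x^{\alpha_i-\eta}\prec b_i\prec x^{\alpha_i+\eta}$, for small $\eta>0$ with $\alpha_i\pm\eta\notin\mathbb Z$. This shows that $b_i$ is regular of index $\alpha_i$. Applying (12) repeatedly to $b_i\prec b_{i'}$ shows that the $b_i$ form a scale.

Under (ii) we have $\log x\prec b_i$, so $x|b_i'|\to\infty$ and $w=1$ is adapted. If (ii) fails, the slowest $b_i$, say $b$, is $O(\log x)$. Take a weight with $w=|b'|$ for large $x$. Then $W\sim|b|\to\infty$, and each $w/|b_i'|$ is bounded and eventually monotone. ∎

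**Lemma 6.2.** *Under (T), the span of $a_1,\dots,a_m$ has a basis that is a scale with positive indices.*

*Proof.* Let $g\in\mathcal T$ and $\lambda_j=\lim xg^{(j+1)}/g^{(j)}$, so that $\lambda_0=\alpha>0$. Integration gives $|g^{(j)}|=x^{\lambda_j+o(1)}$. We show by induction that $\lambda_j=\alpha-j$.

If $\lambda_j\ne0$, then clearly $\lambda_{j+1}=\lambda_j-1$. If $\lambda_j=0$, then $j=\alpha$, so $g^{(j)}\to0$, and also $\lambda_{j+1}\le-1$. If this inequality were strict, then $g^{(j)}(x)=-\int_x^\infty g^{(j+1)}$ would decay like a power of $x$, contradicting $\lambda_j=0$. So $g$ is regular of index $\alpha$.

Let $g,\tilde g$ be linearly independent elements of the span. For each real $\lambda$ and each $j\ge0$, the function $g^{(j)}-\lambda\tilde g^{(j)}$ is eventually nonzero. By continuity, $g^{(j)}/\tilde g^{(j)}$ has a limit in $[-\infty,\infty]$. So we can choose a basis with distinct growth rates.

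If two basis elements have the same index $\alpha$, their $j$th derivatives both tend to infinity in absolute value for $j<\alpha$, and both tend to $0$ for $j\ge\alpha$. By L'Hôpital's rule, the limit of their ratio is the same for every $j$. It is therefore always $0$ or infinite. ∎

**Proof of Theorem A.** Apply Lemma 6.1 and the Main Theorem to $(x,a(x))$. The normalization of rational coordinates is available because each $\varepsilon_j$ eventually has constant sign. This proves (ii)⇒(i) and the weighted statement.

Suppose that (ii) fails. Then some $\varphi=\lambda\cdot a-p$, with $\lambda\in\mathbb R^m$ and $p\in\mathbb R[x]$, is unbounded and $O(\log x)$. By (12), $\varphi'=O(1/x)$. Since $\mathbb E_{n\le N}\log(N/n)\le1$, we get
$$\mathbb E_{n\le N}\big|\lambda\cdot\lfloor a(n)\rfloor-p(n)-\varphi(N)\big|=O(1).$$
Let $\chi(x)=e^{2\pi ix}$ on the circle. For $t>0$, the map
$$\Pi(n,k)=e^{2\pi it(\lambda\cdot k-p(n))}\chi$$
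is a polynomial product for the group of rotations. Its average in (i) equals $e^{2\pi it\varphi(N)}\chi+O(t)$. Both $1$ and $-1$ are limit points of $e^{2\pi it\varphi(N)}$. So the averages diverge when $t$ is small. ∎

**Proof of Theorem B.** By Lemmas 6.1 and 6.2, $a$ has a decomposition (3) for which $w=1$ is adapted. Moreover $V=\mathbb R^m$. Under (T) this holds because the $a_i$ are linearly independent. Under (H) it holds because $\lambda\perp V$ implies $\lambda\cdot a-\lambda\cdot P\to0$.

Apply the Main Theorem to $(x+\frac12,a(x))$. The left side of (2) equals
$$\lim_R\mathbb E_{(n,v)\in B_R}\Pi(n,\lfloor P(n)+v\rfloor).$$
Take $B_R=\{1,\dots,R\}\times[0,R^D]^m$, with a positive integer $D>\deg P$. Translating $v$ removes $P(n)$ at a cost of $o(1)$. What remains is an average of $\Pi$ over a Følner sequence in $\mathbb Z^{1+m}$.

The function $\Pi$ is itself good. This is Proposition 4.1 with $q$ the identity, and with $\phi$ supported near $0$ and $\phi(0)=1$. So all Følner averages of $\Pi$ have the same limit, which proves (2). ∎

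This proof uses only a decomposition (3) with $w=1$ and $V=\mathbb R^m$. The union of two scales with no common index is a scale. So (2) also holds for mixed Hardy and tempered tuples such as
$$\big(x^{3/2},\ x\log x,\ \sqrt x\,(2+\cos\sqrt{\log x})\big).$$

**Proof of Corollary C.** Part 1 is Theorem B with $\Pi(n,k)=\prod_jT_j^kf_j$.

The same limit is obtained along $\lfloor(Qn+b)^c\rfloor$ for all positive integers $Q,b$. We now use [KT, Theorem 1.2]. It applies to commuting transformations and to Hardy iterates $a$ of polynomial growth with $\log x\prec a-p$ for all $p\in\mathbb Q[x]$. It states that if the averages along all progressions $Qn+b$ converge in $L^2$ to one function, then the averages along the primes converge to that function. This gives part 2.

By the Furstenberg–Katznelson theorem [FuK],
$$\lim_N\mathbb E_{n\le N}\,\mu(A\cap T_1^{-n}A\cap\dots\cap T_\ell^{-n}A)>0$$
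for commuting $T_j$ and $\mu(A)>0$. Part 3 follows from parts 1 and 2 and Furstenberg's correspondence principle. ∎

**Remark.** Let $C(n)=\int\Pi(n)\,d\mu$ be a correlation sequence, and let $\psi$ be a nilsequence with $\mathbb E_{n\le N}|C(n)-\psi(n)|^2\to0$. Nilsequences are uniform limits of correlation sequences [F3, Proposition 2.4]. Products and conjugates of correlation sequences are again correlation sequences. Expanding the square as in [FK] and applying Theorem B therefore gives
$$\mathbb E_{n\le N}|C(\lfloor n^c\rfloor)-\psi(\lfloor n^c\rfloor)|^2\to0$$
for non-integer $c>0$. So nil-plus-null decompositions (see [Le]) remain valid along $\lfloor n^c\rfloor$, as predicted in [FK, Conjecture 3].

## 7. Proof of Theorem D

Put $c(k)=\int1_A\prod_jg_j(k)1_A\,d\mu$. We use Leibman's nilpotent Szemerédi theorem [Lb]. It says that for polynomial maps on $\mathbb Z$ whose exponents vanish at $0$, and for $\mu(A)>0$, such an integral is positive at some positive integer. We first make this uniform.

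**Lemma 7.1.** *For every $D\ge1$ there are $R\in\mathbb N$ and $\kappa>0$ such that $\sum_{h=1}^Rc(z(h))\ge\kappa$ for every curve $z(h)=\sum_{l=1}^Dz_lh^l$ with $z_l\in\mathbb Z^m$.*

*Proof.* Each factor $T^{p(z(h))}$ of $g_j(z(h))$ can be written as
$$\prod_{l=1}^{D'}(T^{n_l})^{\binom hl},$$
with integers $n_l$ and with $D'$ independent of $z$. Take one free generator for each of these factors, and let $\tilde G$ be the resulting free nilpotent group of the same step as $G$. We obtain fixed polynomial sequences $\tilde g_j$ in $\tilde G$, with exponents vanishing at $0$. For each $z$, some homomorphism $\tilde G\to G$ sends $\tilde g_j(h)$ to $g_j(z(h))$ for all $j$ and $h$.

Under this homomorphism, the joint law of the functions $(g1_A)_{g\in\tilde G}$ is a shift-invariant probability measure $\rho$ on $\{0,1\}^{\tilde G}$ with $\rho(\omega_1=1)=\mu(A)$. The set of all measures with these two properties is weak\* compact. By Leibman's theorem, the nonnegative continuous functions
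$$\rho\mapsto\rho\big(\omega_1=\omega_{\tilde g_1(h)}=\dots=\omega_{\tilde g_\ell(h)}=1\big),\qquad h\ge1,$$
have no common zero on this set. So a finite sum of them is bounded below by a positive constant. ∎

Decompose $a$ by Lemma 6.1. If $\lambda\perp V$, then $\lambda\cdot a-\lambda\cdot P\to0$, so $\lambda\cdot P(0)=0$ by hypothesis. Thus $P(0)\in V$. Write
$$P_0(n)=P(n)-P(0)=\sum_{l=1}^D\zeta_ln^l,\qquad\zeta_l\in\mathbb R^m,\quad D\ge1 .$$

Choose $\theta\in[\frac13,\frac23]^m$ so that $a+\theta$ is normalized and $\lfloor a(n)+\theta\rfloor=[a(n)]$ for large $n$. Apply the Main Theorem to $a+\theta$, and absorb $P(0)$ into $v$. The limit in Theorem D exists and equals
$$I=\lim_N\mathbb E_{B_N}C,\qquad C(n,v)=c(\lfloor P_0(n)+v+\theta\rfloor),$$
where $B_N=\{1,\dots,N\}\times\{v\in V:|v|\le N\}$.

Take $R,\kappa$ from Lemma 7.1, and put $\eta=1/(4(D+1)R^D)$. Let $\Omega$ be the set of $(n,v)$ for which $v$ and all the $\zeta_ln^l$ lie within $\eta$ of $\mathbb Z^m$ in the sup norm. This is the product of a polynomial Bohr neighborhood of $0$ in $\mathbb Z$ and a Bohr neighborhood of $0$ in $V$. Both are syndetic, so $\Omega$ has positive lower density $\delta$ along $(B_N)$.

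Let $(n,v)\in\Omega$. Rounding $v$ and the $\zeta_ln^l$ gives a curve $z$ as in Lemma 7.1 with
$$\|P_0(hn)+hv-z(h)\|_\infty\le\tfrac14\qquad(1\le h\le R).$$
Hence $C(hn,hv)=c(z(h))$ for these $h$, and
$$\sum_{h=1}^RC(hn,hv)\ge\kappa\,1_\Omega(n,v).$$
Since $C\ge0$, we have $\mathbb E_{(n,v)\in B_N}C(hn,hv)\le h\,\mathbb E_{B_{hN}}C$. Averaging the last display therefore gives $R^2I\ge\kappa\delta>0$. ∎
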